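\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\law}{\mathrm{Law}}

\begin{document}

\title[Coarsening in the zero-range process]{Heavy particles and the $t^{1/3}$
coarsening law for the condensing zero-range process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the symmetric zero-range process on $\Z$ with jump rates
$g(k)=1+b/k+O(k^{-2})$, $b>3$, started from a product measure above the
critical density. Godr\`eche and Grosskinsky, Sch\"utz and Spohn predicted in
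2003 that at time $t$ the excess mass sits in clusters of size $t^{1/3}$. We
prove this law up to logarithmic factors. We also find the exact exponent of
the convergence to the critical product measure. The proof treats the height
function of the process as a system of coalescing particles whose diffusivity
is inversely proportional to their mass, as in the modified massive Arratia
flow of Konarovskyi and von Renesse.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

\subsection{Motivation}
When a conservative particle system is started above its critical density, the
surplus of mass collects in clusters, and large clusters then grow at the
expense of small ones. Physical arguments predict power laws for this
coarsening. For deterministic models, the method of Kohn and Otto \cite{KO}
shows, in a time-averaged sense, that coarsening is not faster than predicted.
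Bounds in the other direction are rare, because they have to exclude that the
system gets stuck.

The standard stochastic model of condensation is the zero-range process with
decreasing rates \cite{DGC,Ev,EH}. Its stationary states are well understood
\cite{JMP,GSS,AL}. Its growth law was predicted by Godr\`eche \cite{Go} and by
Grosskinsky, Sch\"utz and Spohn \cite{GSS} from random walk heuristics and
simulations: for symmetric jumps in one dimension, the clusters should have size
$t^{1/3}$ at time $t$. In this paper we prove this prediction, with bounds from
both sides that hold at every time.

\subsection{The condensing zero-range process}
Let $\N_0=\{0,1,\dots\}$, and let $g:\N_0\to[0,\infty)$ satisfy
\begin{equation}\label{rates}
g(0)=0,\qquad g(k)>0\ \ (k\ge1),\qquad g(k)=1+\frac bk+O(k^{-2}),\qquad b>3 .
\end{equation}
The zero-range process $\eta_t\in\N_0^{\Z}$ evolves as follows. Each site $x$
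sends a particle to each of its two neighbours at rate $g(\eta_t(x))$. As $g$ is
bounded, the process can be built from Poisson clocks on the edges.

Let $\nu$ be the probability measure on $\N_0$ defined by
$g(k+1)\nu(k+1)=\nu(k)$. By \eqref{rates},
\begin{equation}\label{nu}
\nu(k)\asymp(1+k)^{-b},
\end{equation}
so $\nu$ has a finite variance. Its mean $\rho_c$ is the \emph{critical
density}. The product measure with marginal $\nu$ is reversible, and it has the
largest density among the homogeneous invariant product measures. We assume that
\begin{enumerate}
\item[(I)] the variables $\eta_0(x)$, $x\in\Z$, are independent and identically
distributed, with a finite exponential moment and with mean $\rho>\rho_c$.
\end{enumerate}
Poisson, geometric and constant initial data are examples.

The rigorous results on the dynamics of condensation that we know of concern
other regimes. Beltr\'an, Jara and Landim \cite{BJL} describe the formation of
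the condensate on a \emph{fixed} finite set of sites, as the number of particles
tends to infinity. The motion of a condensate that has already formed is studied
in \cite{BL} on a fixed set, and in \cite{AGL} in the thermodynamic limit.
Mean-field equations on the complete graph are derived in \cite{GJ}, and the
hydrodynamic limit for subcritical profiles in \cite{St}. Growth rates have been
studied for the cluster-cluster model, in which clusters merge irreversibly and
never shed particles, see \cite{BPSS} and the references there. We are not aware
of an earlier proof of a growth law for the process \eqref{rates} on an infinite
lattice.

\subsection{Main results}

\subsubsection{The growth law}
The usual measure of the cluster size is the second moment of the occupation
number \cite{Go}. Up to the factor $\rho$, it is the mean size of the cluster
that contains a typical particle.

\begin{thm}\label{thm_growth}
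Assume \eqref{rates} and (I). There are constants $c,C>0$ such that
\begin{equation}\label{second}
c\,\frac{t^{1/3}}{\log^2t}\le \E\,\eta_t(0)^2\le C\,t^{1/3}\log t,\qquad t\ge2 .
\end{equation}
Moreover, the whole excess mass is found on this scale:
\begin{equation}\label{excess}
\lim_{t\to\infty}\E\Big[\eta_t(0);\ \frac{t^{1/3}}{\log^3t}<\eta_t(0)\le
t^{1/3}\log^2t\Big]=\rho-\rho_c .
\end{equation}
\end{thm}

\subsubsection{Relaxation to the critical measure}
For probability measures on a countable set, let
$d_H(p,p')^2=\sum_k(\sqrt{p(k)}-\sqrt{p'(k)})^2$ be the squared Hellinger
distance and $\Ent(p\,|\,p')$ the relative entropy. Recall that
$d_H^2\le\Ent$. We write $\nu^I$ for the product measure on $\N_0^I$.

\begin{thm}\label{thm_relax}
Assume \eqref{rates} and (I). For all large $t$ and every non-empty finite
interval $I\subset\Z$,
\[
c\,\frac{t^{-1/3}}{\log t}\le d_H\big(\law(\eta_t|_I),\nu^I\big)^2\le
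C\,|I|\,t^{-1/3}\log^2t .
\]
\end{thm}

Both theorems are derived from an entropy estimate in finite volume. Fix numbers
$\rho_c<\rho_-<\rho<\rho_+$. Let $\Lambda=\{1,\dots,n\}$, and suppress all jumps
out of $\Lambda$. A configuration on $\Lambda$ is called \emph{regular} if its
density on every interval of length at least $\log^2n$ lies in
$[\rho_-,\rho_+]$. For a fixed regular initial configuration, let $\mu_s$ be the
law of the process at time $s$, and put
\[
H(s)=\frac1n\,\Ent(\mu_s\,|\,\nu^\Lambda).
\]

\begin{thm}\label{thm_entropy}
There are constants $C$ and $t_0$, depending only on $g$ and $\rho_\pm$, such
that for $t\ge t_0$, $t^2\le n\le t^5$ and every regular initial configuration,
\[
H(t)\le C\,t^{-1/3}\log^2t .
\]
\end{thm}

\subsubsection{Plateaus as heavy particles}
The proof is guided by the modified massive Arratia flow of Konarovskyi and von
Renesse \cite{KvR}, see also \cite{Ko}. This flow is a random non-decreasing step
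function $y(\cdot,t)$. Each plateau moves as a martingale whose variance rate is
the inverse of its length (its mass), and plateaus merge when they meet. In the
notation of \cite{KvR}, $dy=\mathrm{pr}_y\,dW$, so the mean of $\|y\|_{L_2}^2$
grows at a rate equal to the mean number of plateaus.

The same mechanism is present in the zero-range process. Consider a height
function $h$, whose increments are the occupation numbers minus a fixed profile.
Let $x<x'$ be two sites. The average of $h$ over $[x,x')$ has drift
\[
\frac{g(\eta(x'))-g(\eta(x))}{x'-x},
\]
and its quadratic variation grows at a rate of order $1/(x'-x)$. If $x$ and $x'$
carry consecutive large clusters, the numerator is small. Heuristically, the
stretch between them is then a heavy particle of mass $x'-x$, and the clusters
are the gaps between such particles. Closing a gap of size $m$ between particles
of mass $m$ takes time $m^2\cdot m$.

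We do not prove convergence to a flow, and we use no theorem of \cite{KvR}. The
picture enters through three estimates. In Proposition~\ref{prp_height} we apply
the generator to convex functionals of $h$. Drift and quadratic variation
combine into one bounded local function of $\nu$-mean zero, which plays the role
of the number of plateaus. This shows that large regions without excess mass are
very rare. In Lemma~\ref{lem_pair} we move single plateaus, which produces the
time scale $m^3$. In Proposition~\ref{prp_third} the $L_2$-norm of $h$ limits the
size of the clusters.

The other tools are also not new. Section~\ref{sec_local} is a quantitative form
of the one-block estimate of Guo, Papanicolaou and Varadhan \cite{GPV}. Revealing
the sites one at a time goes back to Lu and Yau \cite{LY}, and the use of
martingale increments in Lemma~\ref{lem_pin} is a version of the pinning argument
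of \cite{Mo}. The bound on the displacement by the dissipation in
Proposition~\ref{prp_third} follows \cite{KO}.

\begin{rmk}
We expect that \eqref{second} holds without the logarithms, but we do not prove
this. The range $2<b\le3$, asymmetric jumps and higher dimensions are not treated
here.
\end{rmk}

{\it Plan of the paper.} Section~\ref{sec_local} relates the entropy production
to local equilibrium. Section~\ref{sec_height} studies the height function.
Theorem~\ref{thm_entropy} is proved in Section~\ref{sec_entropy}, and
Theorems~\ref{thm_growth} and~\ref{thm_relax} in Section~\ref{sec_proofs}. Two
deterministic lemmas are placed in the appendix.

\section{Entropy production and local equilibrium}\label{sec_local}

Until the end of Section~\ref{sec_third} we work on $\Lambda$ with a fixed
regular initial configuration. Constants $c,C$ depend only on $g$ and $\rho_\pm$,
and may change from line to line. We write $g_x=g(\eta(x))$ and $\mu[f]=\int
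f\,d\mu$. An \emph{$\ell$-partition} is a partition into intervals whose lengths
lie between $\ell$ and $2\ell$.

\subsection{The Dirichlet form}
Let $\mu$ be a finite measure on $\N_0^\Lambda$ with finite support. Let
$\delta_x$ denote the configuration with one particle at $x$. For
$\xi\in\N_0^\Lambda$ and $x\in\Lambda$ put
\[
u_\xi(x)=\big(g(\xi(x)+1)\,\mu(\xi+\delta_x)\big)^{1/2},
\]
so that
\begin{equation}\label{palm}
\sum_\xi u_\xi(x)^2f(\xi)=\mu\big[g_x\,f(\eta-\delta_x)\big].
\end{equation}
For an interval $I\subset\Lambda$ define
\[
\D_I(\mu)=\sum_\xi\ \sum_{x,\,x+1\in I}\big(u_\xi(x+1)-u_\xi(x)\big)^2,
\qquad D(s)=\frac1n\,\D_\Lambda(\mu_s).
\]
If $W\ge0$ is a function which is unchanged by jumps inside $I$, then
\begin{equation}\label{weight}
\D_I(W\mu)\le(\sup W)\,\D_I(\mu).
\end{equation}

With $u$ built from $\mu_s$, the forward equation reads
\begin{equation}\label{forward}
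\frac{d}{ds}\mu_s[f]=-\sum_{x<n}\sum_\xi\big(u_\xi(x+1)^2-u_\xi(x)^2\big)
\big(f(\xi+\delta_{x+1})-f(\xi+\delta_x)\big).
\end{equation}
The function $f=\log(\mu_s/\nu^\Lambda)$ satisfies
$f(\xi+\delta_x)=\log(u_\xi(x)^2/\nu^\Lambda(\xi))$. Since
$(y^2-z^2)\log(y^2/z^2)\ge4(y-z)^2$, we obtain the first of the bounds
\begin{equation}\label{dissip}
H'(s)\le-4D(s),\qquad H(0)\le C .
\end{equation}
The second follows from \eqref{nu}, because the total density is at most
$\rho_+$.

\subsection{Empirical distributions}
For a probability measure $p$ on $\N_0$ set
\[
e_k(p)=g(k+1)p(k+1)-p[g]\,p(k),\qquad k\ge0 .
\]
These quantities vanish for the marginals of the invariant product measures, in
particular for $\nu$, which has $\nu[g]=1$. For $a\ge0$ let
\begin{equation}\label{w}
w_a(k)=g(k)-(g(k)-1)(k-a).
\end{equation}
By \eqref{rates}, $w_a(k)$ is bounded uniformly in $k$, for $a$ in a bounded set.

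For an interval $I$, let $p_I$ be the empirical distribution of
$(\eta(x))_{x\in I}$, let $\bar\eta_I$ be its mean, and let $\phi_I=p_I[g]$. We
call $\phi_I$ the \emph{fugacity} in $I$.

\begin{lem}\label{lem_block}
Let $J\subset I$ be intervals and $k\ge0$. Then
\begin{align}
\mu\big[e_k(p_I)^2\big]&\le C\big(\mu[1]/|I|+|I|\,\D_I(\mu)\big),\label{b1}\\
\mu\big[p_I[w_{\bar\eta_I}]^2;\ \bar\eta_I\le2\rho_+\big]&\le
C\big(\mu[1]/|I|+|I|\,\D_I(\mu)\big),\label{b2}\\
\mu\big[(\phi_J-\phi_I)^2\big]&\le C\big(\mu[1]/|J|+|I|\,\D_I(\mu)\big).\label{b3}
\end{align}
\end{lem}

\begin{proof}
For \eqref{b2} we may assume, by \eqref{weight}, that $\mu$ is concentrated on
$\{\bar\eta_I\le2\rho_+\}$. In the three cases we define a function $S$,
coefficients $c_x$, $x\in I$, and a number $\epsilon$ by
\begin{align*}
S&=e_k(p_I),& c_x&=\frac{\I_{\{\eta(x)=k\}}-p_I(k)}{|I|},&\epsilon&=1/|I|,\\
S&=-p_I[w_{\bar\eta_I}],& c_x&=\frac{\eta(x)-\bar\eta_I}{|I|},&\epsilon&=1/|I|,\\
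S&=\phi_J-\phi_I,& c_x&=\frac{\I_J(x)}{|J|}-\frac1{|I|},&\epsilon&=1/|J| .
\end{align*}
In the second case, \eqref{w} gives
$S=|I|^{-1}\sum_{x\in I}g_x(\eta(x)-1)-\phi_I\bar\eta_I$. In each case $S$ and
$\sum_x|c_x|$ are bounded on the configurations involved, and $\sum_xc_x=0$.
Removing a particle from $I$ changes $S$ by at most $C\epsilon$, and
\[
\sum_{x\in I}g_x|c_x(\eta-\delta_x)|\le C,\qquad
\Big|S(\eta)-\sum_{x\in I}g_x\,c_x(\eta-\delta_x)\Big|\le C\epsilon .
\]
Hence, by \eqref{palm},
\[
\mu[S^2]\le C\epsilon\,\mu[1]+\sum_\xi S(\xi)\sum_{x\in I}c_x(\xi)\,u_\xi(x)^2 .
\]
Since the $c_x$ sum to zero, the inner sum is bounded in absolute value by
$C\sum_{x,x+1\in I}|u_\xi(x+1)^2-u_\xi(x)^2|$. By the Cauchy--Schwarz inequality
and \eqref{palm}, the double sum is at most
\[
C\,\D_I(\mu)^{1/2}\Big(\sum_{x\in I}\sum_\xi S(\xi)^2u_\xi(x)^2\Big)^{1/2}
\le C\big(|I|\,\D_I(\mu)\big)^{1/2}\big(\mu[S^2]+\epsilon^2\mu[1]\big)^{1/2}.
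\]
Young's inequality now gives all three estimates.
\end{proof}

Put $\alpha=4b+8$ and $\beta=2\alpha+4$. For an integer $L\ge1$ define
\[
\mathcal E_L(p)=L^{2\alpha}\sum_{k\le L^4}e_k(p)^2,\qquad
\chi_L(k)=\I_{\{k\ge L\}}-(g(k)-1)(k-L)_+ .
\]
If $W\ge0$ is unchanged by jumps inside $I$, then \eqref{b1}, applied to $W\mu$,
and \eqref{weight} give
\begin{equation}\label{b4}
\mu\big[W\mathcal E_L(p_I)\big]\le
CL^\beta\big(\mu[W]/|I|+(\sup W)\,|I|\,\D_I(\mu)\big).
\end{equation}
The next lemma is proved in Appendix~\ref{app1}. Let $\rho_*=(\rho_c+\rho_-)/2$.

\begin{lem}\label{lem_det}
We have $|\chi_L|\le C\,\I_{[L,\infty)}$ and $\nu[\chi_L]=0$. If $L$ is large
enough, $p$ has mean at most $\sqrt L$, and $a\in[\rho_*,2\rho_+]$, then
\begin{align}
p[w_a]&\le C\big(L^{-1/2}+\mathcal E_L(p)\big),\label{d1}\\
(p[g]-1)^2&\le C\big(p[w_a]^2+p[\chi_L]^2+\mathcal E_L(p)\big).\label{d2}
\end{align}
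\end{lem}

\section{The height function}\label{sec_height}

In this section and the next, $t$ is large and $t^2\le n\le t^5$. We set
\[
\kappa=\frac1{10(\beta+1)},\quad L=\lceil t^\kappa\rceil,\quad
\ell=\lceil L^{\beta+1}\rceil,\quad r_0=t^{1/2}L^{-1/4},\quad r=t^{1/2}L^{-1/8}.
\]
Then $\ell\asymp t^{1/10}$. For large $t$ we have $\log^2n\le\ell$,
$\ell L\le r_0\le r/4$ and $\ell^3\le t^{-1/2}r^2$.

Fix an $\ell$-partition of $\Lambda$, whose elements we call blocks. Let
$a_I\in[\rho_-,\rho_+]$ be the initial density of the block $I$, and put
$a(x)=a_I$ for $x\in I$. The \emph{height function} is
\[
h(x)=\sum_{z=1}^x\big(\eta(z)-a(z)\big),\qquad x=0,\dots,n,
\]
and $h_s$ denotes its value at time $s$. We have $|h_0|\le C\ell$. At all times
$h$ vanishes at $0$ and at $n$, and it decreases by at most $\rho_+$ per step.
Therefore it has the following property.
\begin{enumerate}
\item[(P)] If $|h(x)|\ge y$, then on one side of $x$ all points within distance
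$y/(2\rho_+)$ belong to $\{0,\dots,n\}$ and satisfy $|h|\ge y/2$.
\end{enumerate}

\subsection{A tail estimate}
The point of the next proposition is that $r$ is smaller than the diffusive scale
$t^{1/2}$ by a power of $t$, while the probability is much smaller than
$t^{-1/3}$.

\begin{prp}\label{prp_height}
For all $s\le t$,
\[
\frac1n\sum_x\p\{|h_s(x)|\ge r/2\}\le Ct^{-1/2}.
\]
\end{prp}

\begin{proof}
Let $q=4/\kappa$ and $W(y)=\min\{\max\{|y|,r_0\},r\}^q$. Define $F$ by $F''=W$
and $F(0)=F'(0)=0$. Since $W(y/2)\ge2^{-q}W(y)$, we have $F(y)\ge cy^2W(y)$. We
will use that
\begin{equation}\label{Wprop}
W(y')\le W(y)\,e^{q|y-y'|/r_0},\qquad W(y)\le r_0^q+Cr_0^{-2}F(y).
\end{equation}

For $0<x<n$, the height $h(x)$ decreases by one at rate $g_x$ and increases by
one at rate $g_{x+1}$. Let $\mathcal L$ be the generator. By Taylor's formula and
\eqref{Wprop},
\[
\mathcal LF(h(x))\le(g_{x+1}-g_x)F'(h(x))
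+\tfrac12(1+C/r_0)(g_x+g_{x+1})W(h(x)).
\]
We sum by parts, using $F'(h(0))=F'(h(n))=0$. This gives
$\mathcal L\sum_xF(h(x))\le\sum_{x\in\Lambda}Z_x$, where
\begin{align*}
Z_x={}&-(g_x-1)\big(F'(h(x))-F'(h(x-1))\big)\\
&+\tfrac12(1+C/r_0)\,g_x\big(W(h(x-1))+W(h(x))\big).
\end{align*}
If $\eta(x)$ exceeds a suitable constant, then $g_x\ge1$ and $h(x)\ge h(x-1)$, so
the first term is not positive. Otherwise $|h(x)-h(x-1)|\le C$. In both cases
\begin{equation}\label{Zcrude}
Z_x\le C\big(W(h(x-1))+W(h(x))\big).
\end{equation}

Write a block as $I=(x_I,x_I']$ and put $W_I=W(h(x_I))$. We call $I$ \emph{dense}
if $\bar\eta_I>\sqrt L$.

Suppose that $I$ is not dense. Then $h$ oscillates by at most $C\ell\sqrt L$ on
$[x_I,x'_I]$. On the corresponding range of heights,
$W=W_I(1+O(L^{-1/2}))$. The function $(g(k)-1)(k-a_I)$ is bounded. Hence
\eqref{w} and \eqref{d1} give
\begin{equation}\label{light}
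\sum_{x\in I}Z_x\le|I|\,W_I\big(p_I[w_{a_I}]+CL^{-1/2}\big)
\le C\ell\,W_I\big(L^{-1/2}+\mathcal E_L(p_I)\big).
\end{equation}

Suppose that $I$ is dense, and let $W_I^*$ be the maximum of $W(h(x))$ over
$x_I\le x\le x_I'$. The interval $[h(x_I),h(x_I')]$ has length at least
$\ell\sqrt L/2$, and all these heights $h(x)$ lie within distance $2\rho_+\ell$
of it. By \eqref{Wprop}, it contains a subinterval of length $\ell\sqrt L/2$ on
which $W\ge cW_I^*$. Thus
\[
F'(h(x_I'))-F'(h(x_I))\ge c\,\ell\sqrt L\,W_I^* .
\]
For an arbitrary block the left-hand side is at least $-C\ell W_I$, and its sum
over all blocks is zero. Together with \eqref{Zcrude} this yields
\begin{equation}\label{dense}
\sum_{I\text{ dense}}\ \sum_{x\in I}Z_x\le C\sum_{I\text{ dense}}\ell\,W_I^*
\le CL^{-1/2}\sum_I\ell\,W_I .
\end{equation}

We add \eqref{light} and \eqref{dense} and take expectations. The weight
$W_I\le r^q$ is unchanged by jumps inside $I$, so \eqref{b4} applies. Since
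$L^\beta\le\ell/L$, we get
\[
\frac{d}{ds}\E\sum_xF(h_s(x))\le CL^{-1/2}\,\E\sum_I\ell\,W_I+C\ell^3r^q\,nD(s).
\]
Next, $\sum_I\ell W_I\le C\sum_xW(h(x))$. Indeed, if $|h(x_I)|\le r_0$, then
$W_I$ is the minimum of $W$. Otherwise (P) gives $\ell$ points next to $x_I$ at
which $W(h)\ge2^{-q}W_I$.

Put $\Phi(s)=n^{-1}\E\sum_xF(h_s(x))$. By \eqref{Wprop} and
$L^{-1/2}=r_0^2/t$,
\[
\Phi'(s)\le\frac Ct\big(r_0^{q+2}+\Phi(s)\big)+C\ell^3r^qD(s).
\]
We have $\Phi(0)\le Cr_0^{q+2}$, and $\int_0^\infty D\,ds\le C$ by
\eqref{dissip}. By Gronwall's lemma, $\Phi(s)\le C(r_0^{q+2}+\ell^3r^q)$ for
$s\le t$. Finally, $F(y)\ge cr^{q+2}$ for $|y|\ge r/2$. So the quantity in the
statement is at most
\[
C\big((r_0/r)^q+\ell^3/r^2\big)\le C\big(L^{-q/8}+t^{-1/2}\big)\le Ct^{-1/2}.
\qedhere
\]
\end{proof}

\subsection{The fugacity is close to one}
From now on
\[
m=\lceil t^{1/3}/\log t\rceil .
\]
Let $R=\lceil A_0r\rceil$, where the constant $A_0\ge1$ satisfies
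$2/A_0\le\rho_--\rho_*$. Fix an $R$-partition of $\Lambda$, whose elements we
call windows, and an $m$-partition $\mathcal B$ that refines it. Define
\[
\Gamma(s)=\frac mn\sum_{J\in\mathcal B}\mu_s\big[(\phi_J-1)^2\big].
\]

\begin{prp}\label{prp_fug}
For all $s\le t$,
\[
\Gamma(s)\le C\Big(\frac1m+m^3D(s)+\frac{H(s)}{\log^2t}\Big).
\]
\end{prp}

\begin{proof}
For a window $I$ let $G_I=\{\rho_*\le\bar\eta_I\le2\rho_+\}$. If $G_I$ fails,
then $|h|\ge r$ at one of the two ends of $I$. By (P), the number of such windows
is at most $Cr^{-1}\#\{x:|h(x)|\ge r/2\}$. Hence Proposition~\ref{prp_height}
gives
\begin{equation}\label{badwin}
\frac Rn\sum_I\mu_s(G_I^c)\le Ct^{-1/2}\le\frac Cm .
\end{equation}

Let $M=\lceil\log^2t\rceil$ and $Y_I=p_I[\chi_M]^2\,\I_{G_I}$. On $G_I$ we apply
\eqref{d2} with $M$ in place of $L$ and with $a=\bar\eta_I$. By \eqref{b2} and
\eqref{b4},
\begin{equation}\label{fugI}
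\mu_s\big[(\phi_I-1)^2\big]\le C\Big(\mu_s(G_I^c)+\mu_s[Y_I]
+M^\beta\big(1/R+R\,\D_I(\mu_s)\big)\Big).
\end{equation}

To bound $\mu_s[Y_I]$, note that $|p_I[\chi_M]|\le C/M$ on $G_I$, by Markov's
inequality. Under $\nu$, the function $\chi_M$ is bounded and centred, with
variance at most $C/M$. For $0\le y\le C/M$, Bernstein's inequality gives
\[
\nu^I\{|p_I[\chi_M]|\ge y\}\le2\exp(-cMRy^2).
\]
Thus $\nu^I[\exp(c'MRY_I)]\le C$ for some $c'>0$. Let $H_I$ be the relative
entropy of the marginal of $\mu_s$ on $I$ with respect to $\nu^I$. The entropy
inequality gives $\mu_s[Y_I]\le C(H_I+1)/(MR)$. Since $\nu^\Lambda$ is a product
measure, $\sum_IH_I\le nH(s)$.

We average \eqref{fugI} over the windows and use \eqref{badwin}:
\[
\frac Rn\sum_I\mu_s\big[(\phi_I-1)^2\big]\le
C\Big(\frac1m+\frac{H(s)}M+\frac{M^\beta}R+M^\beta R^2D(s)\Big).
\]
By \eqref{b3}, passing from the windows to the intervals of $\mathcal B$ inside
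them costs at most $C(1/m+R^2D(s))$. Finally $R^2\asymp tL^{-1/4}$, so for large
$t$ we have $M^\beta/R\le1/m$ and $M^\beta R^2\le m^3$.
\end{proof}

\section{Decay of the entropy}\label{sec_entropy}

In this section we fix $s\le t$, write $\mu=\mu_s$, and omit the argument $s$ of
$H$, $D$ and $\Gamma$. Let $K=\lceil\sqrt m\,\rceil$. Sites with at most $K$
particles will be compared with the fugacity nearby. Sites with more particles
will be compared with each other.

\subsection{Small occupation numbers}
For a probability measure $p$ on $\N_0$ and $0\le\varphi\le\sup g$ put
\begin{align*}
Q(p,\varphi)&=\sum_{k\ge0}\Big(\sqrt{g(k+1)p(k+1)}-\sqrt{\varphi\,p(k)}\Big)^2,\\
\Xi(p,\varphi)&=K^2Q(p,\varphi)\,\I_{\{\varphi\ge1/2\}}+(\varphi-1)^2+K^{-2}.
\end{align*}
The following Hardy-type estimate is proved in Appendix~\ref{app2}.

\begin{lem}\label{lem_hardy}
For every $\theta>0$ there is a constant $C_\theta$, independent of $K$, $p$ and
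$\varphi$, such that
\begin{align}
p\big((K,2K]\big)&\le C_\theta\,\Xi(p,\varphi)+\theta\,p\big((K,\infty)\big),
\label{h1}\\
d_H(p,\nu)^2&\le C\,\Xi(p,\varphi)+C\,p\big((K,\infty)\big).\label{h2}
\end{align}
\end{lem}

Let $\F_x=\sigma(\eta(1),\dots,\eta(x))$, and let $p_x$ be the conditional law of
$\eta(x)$ given $\F_{x-1}$, under $\mu$. If $x\in B\in\mathcal B$ and $J$ is the
next interval of $\mathcal B$ to the right of $B$, set
$\varphi_x=\mu[\phi_J\,|\,\F_{x-1}]$. On the last interval set $\varphi_x=0$.

\begin{lem}\label{lem_pin}
We have
\[
\frac1n\sum_x\mu\big[\Xi(p_x,\varphi_x)\big]\le C\Big(\frac1m+m^3D+\Gamma\Big).
\]
\end{lem}

\begin{proof}
The last interval contributes at most $Cm/n\le C/m$. Let $B$ and $J$ be
consecutive intervals, let $x\in B$, and put $\varphi_x'=\mu[\phi_J\,|\,\F_x]$.

Fix values $\omega$ at the sites $1,\dots,x-1$ and a value $k$ at $x$. Let
$\mathcal X$ be the set of configurations with these values. Consider the two
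vectors
\[
U(\xi,z)=|J|^{-1/2}u_\xi(x),\qquad U'(\xi,z)=|J|^{-1/2}u_\xi(z),\qquad
(\xi,z)\in\mathcal X\times J .
\]
Write $\mu(\omega)$ for the probability of $\omega$. Since $J$ lies to the right
of $x$, \eqref{palm} gives
\[
\|U\|^2=\mu(\omega)\,g(k+1)\,p_x(k+1),\qquad
\|U'\|^2=\mu(\omega)\,p_x(k)\,\varphi'_x(\omega,k).
\]
We use $|\,\|U\|-\|U'\|\,|\le\|U-U'\|$ and sum over $\omega$ and $k$. Then
\[
\sum_{\omega,k}\big(\|U\|-\|U'\|\big)^2\le
\frac1{|J|}\sum_{z\in J}\sum_\xi\big(u_\xi(x)-u_\xi(z)\big)^2
\le4m\,\D_{B\cup J}(\mu).
\]
On $\{\varphi_x\ge1/2\}$ we have
$(\sqrt{\varphi_x'}-\sqrt{\varphi_x})^2\le2(\varphi_x'-\varphi_x)^2$. Therefore
\[
\mu\big[Q(p_x,\varphi_x);\ \varphi_x\ge1/2\big]\le
8m\,\D_{B\cup J}(\mu)+4\,\mu\big[(\varphi'_x-\varphi_x)^2\big].
\]
The differences $\varphi_x'-\varphi_x$, $x\in B$, are the increments of a
martingale. So their second moments add up to at most $\mu[(\phi_J-1)^2]$. By
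Jensen's inequality, also $\mu[(\varphi_x-1)^2]\le\mu[(\phi_J-1)^2]$. As
$K^2\asymp m$, we obtain
\[
\sum_{x\in B}\mu\big[\Xi(p_x,\varphi_x)\big]\le
C\big(m^3\D_{B\cup J}(\mu)+m\,\mu[(\phi_J-1)^2]+1\big).
\]
It remains to sum over $B$.
\end{proof}

\subsection{Moving a plateau}
For $A\subset\N_0$ let $N(A)=n^{-1}\sum_x\mu\{\eta(x)\in A\}$. In the next
estimate, the factor $m^3$ is the product of a squared gap $m^2$ and of the mass
$m$ of a plateau.

\begin{lem}\label{lem_pair}
There is a constant $C_1$ such that
\[
N\big((K,\infty)\big)\le C_1N\big((K,2K]\big)+C\Big(\frac1m+m^3D\Big).
\]
\end{lem}

\begin{proof}
We call $x<z$ a \emph{pair} of $\eta$ if $\eta(x),\eta(z)>K$ and $\eta\le K$ at
all sites between them. The number of sites with $\eta>K$ exceeds the number of
pairs by at most one. There are at most $n/m$ pairs with $z-x>m$, and at most
$\rho_+n/m$ pairs with both values above $m$. The mean number of pairs with a
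value in $(K,2K]$ is at most $2nN((K,2K])$. By symmetry, it remains to estimate
the mean number of pairs with
\begin{equation}\label{pairs}
z-x\le m,\qquad 2K<\eta(x)\le m,\qquad\eta(x)\le\eta(z).
\end{equation}

Fix $x<z\le x+m$, the sum $\sigma=\eta(x)+\eta(z)$, and the values at all other
sites, those between $x$ and $z$ being at most $K$. Let $f(i)^2$ be the
$\mu$-probability of the resulting configuration with $\eta(x)=i$. Let $\xi^i$ be
the configuration with the values $i$ at $x$ and $\sigma-i-1$ at $z$. Put
$\pi(i)=\nu(i)\nu(\sigma-i)$ and
\[
d_i=u_{\xi^i}(x)-u_{\xi^i}(z)=\sqrt{g(i+1)}\,f(i+1)-\sqrt{g(\sigma-i)}\,f(i).
\]
Since $g(i+1)\pi(i+1)=g(\sigma-i)\pi(i)$, we have
\[
\frac{f(i+1)}{\sqrt{\pi(i+1)}}-\frac{f(i)}{\sqrt{\pi(i)}}
=\frac{d_i}{\sqrt{g(\sigma-i)\pi(i)}} .
\]
By \eqref{nu}, $\pi(k)/\pi(i)\le C(i/k)^b$ for $1\le i\le k\le\sigma/2$. Let
$\bar k=\min\{m,\lfloor\sigma/2\rfloor\}$. For $K<j\le2K<k\le\bar k$, summation
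from $j$ to $k-1$ and the Cauchy--Schwarz inequality give
\[
f(k)^2\le C(K/k)^bf(j)^2+Cm\sum_{K<i<\bar k}d_i^2 .
\]
We average over $j$ and sum over $k$:
\begin{equation}\label{pairhardy}
\sum_{2K<k\le\bar k}f(k)^2\le C\sum_{K<j\le2K}f(j)^2+Cm^2\sum_{K<i<\bar k}d_i^2 .
\end{equation}
Moreover,
\[
d_i^2\le m\sum_{x\le y<z}\big(u_{\xi^i}(y+1)-u_{\xi^i}(y)\big)^2 .
\]

Now we sum \eqref{pairhardy} over all the fixed data for which $\bar k>2K$. The
left-hand side becomes the mean number of pairs satisfying \eqref{pairs}. The
first term on the right gives at most $CnN((K,2K])$, since a site is the left end
of at most one pair. For $K<i<\bar k$, the sites $x,z$ form a pair of $\xi^i$,
and in a given configuration each edge lies inside at most one pair. So the last
term gives at most $Cm^3\D_\Lambda(\mu)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_entropy}}
Put $\Delta=1/m+m^3D+\Gamma$. We apply \eqref{h1} to $(p_x,\varphi_x)$ with
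$\theta=1/(2C_1)$, take expectations and average over $x$. By
Lemma~\ref{lem_pin},
\[
N\big((K,2K]\big)\le C\Delta+\frac1{2C_1}N\big((K,\infty)\big).
\]
Together with Lemma~\ref{lem_pair}, this gives $N((K,\infty))\le C\Delta$. Then
\eqref{h2} yields
\begin{equation}\label{hell}
\frac1n\sum_x\mu\big[d_H(p_x,\nu)^2\big]\le C\Delta .
\end{equation}

For $y\ge0$ we have $y\log y-y+1\le C\log(e+y)(\sqrt y-1)^2$. By \eqref{nu},
$p(k)/\nu(k)\le C(1+k)^b$ for any probability measure $p$. Hence
\begin{align*}
\Ent(p\,|\,\nu)&\le C\sum_k\log(2+k)\big(\sqrt{p(k)}-\sqrt{\nu(k)}\big)^2\\
&\le C\log m\,\Big(d_H(p,\nu)^2+\frac1m\sum_kk\,\big(p(k)+\nu(k)\big)\Big),
\end{align*}
where we split the sum at $k=m$. The chain rule gives
$nH=\sum_x\mu[\Ent(p_x\,|\,\nu)]$, and the total density is at most $\rho_+$. So
\eqref{hell} implies $H\le C\Delta\log t$.

We now insert Proposition~\ref{prp_fug}. The resulting term $CH/\log t$ can be
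absorbed on the left for large $t$. We arrive at
\[
H(s)\le C_2\log t\,\Big(\frac1m+m^3D(s)\Big),\qquad s\le t .
\]
By \eqref{dissip}, this is a differential inequality for $H$, which gives
\[
H(t)\le\frac{C_2\log t}m+H(0)\exp\Big(-\frac{4t}{C_2m^3\log t}\Big).
\]
The first term is at most $Ct^{-1/3}\log^2t$, and the second is at most
$C\exp(-c\log^2t)$. \qed

\section{Proof of the growth law}\label{sec_proofs}

\subsection{The clusters are not too large}\label{sec_third}

\begin{prp}\label{prp_third}
Let $t$ be large and $t^2\le n\le2t^2$. For every regular initial configuration,
\[
\frac1n\sum_x\mu_t\big[\eta(x)^3\big]\le Ct^{2/3}\log^2t .
\]
\end{prp}

\begin{proof}
Let $h$ be the height function of Section~\ref{sec_height}, and put
$V(s)=1+n^{-1}\sum_x\E\,h_s(x)^2$. Then $V(0)\le C\ell^2\le Ct^{2/3}$. A jump
across the edge $(x,x+1)$ changes $\sum_zh(z)^2$ by at most $2|h(x)|+1$, where
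$h(x)$ may be taken before or after the jump. By \eqref{forward}, \eqref{palm}
and the Cauchy--Schwarz inequality, $|V'|\le C\sqrt{DV}$. Hence
\[
\sqrt{V(t)}\le Ct^{1/3}+C\int_0^t\sqrt{D(s)}\,ds .
\]
By \eqref{dissip}, the integral over $[0,t^{2/3}]$ is at most $Ct^{1/3}$.
Theorem~\ref{thm_entropy} applies at every time $s\in[t^{2/3}/2,t]$. For such
$s$,
\[
\int_s^{2s}\sqrt{D(s')}\,ds'\le\sqrt{sH(s)}\le Cs^{1/3}\log t .
\]
Summing over $s=2^{-j}t$, we find $V(t)\le Ct^{2/3}\log^2t$.

To pass from heights to occupation numbers, we use the identity
\[
\sum_{x\in\Lambda}\big(h(x)^3-h(x-1)^3\big)=0 .
\]
If $\eta(x)\ge a(x)$, the summand is at least $(\eta(x)-a(x))^3/4$. Otherwise
$|h(x)-h(x-1)|\le\rho_+$, and the summand is at least $-C(h(x)^2+1)$. Therefore
$\sum_x\eta(x)^3\le C\sum_x(h(x)^2+1)$, and the claim follows.
\end{proof}

\subsection{Proof of Theorems~\ref{thm_growth} and~\ref{thm_relax}}
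Now $\eta_t$ is the process on $\Z$, and constants may also depend on the initial
law. The variable $\eta_t(0)$ is at most $\eta_0(0)$ plus a Poisson variable with
mean $Ct$. So $\E\,\eta_t(0)^6\le Ct^6$ for $t\ge2$. By translation invariance
and conservation of mass, $\E\,\eta_t(0)=\rho$. In particular, \eqref{second}
holds for bounded $t$, and we may assume that $t$ is large.

Let $n=\lceil t^2\rceil$. Construct the process $\eta^\Lambda$ on $\Lambda$ from
the same initial values and the same clocks as $\eta$. By (I) and Chernoff's
bound, $\eta_0|_\Lambda$ fails to be regular with probability at most
$n^2\exp(-c\log^2n)$. A discrepancy between the two processes starts at an end of
$\Lambda$, and it crosses an edge only when a clock on that edge rings. Hence it
travels the distance $n/8$ by time $t$ with probability at most $e^{-t}$. So,
outside an event of probability $t^{-10}$, the initial configuration is regular
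and $\eta_t=\eta_t^\Lambda$ on $[n/8,7n/8]$.

We average over $x\in[n/4,3n/4]$ and use translation invariance.
Proposition~\ref{prp_third} and the bound on the sixth moment give
\begin{equation}\label{third}
\E\,\eta_t(0)^3\le Ct^{2/3}\log^2t .
\end{equation}

Next we prove the upper bound of Theorem~\ref{thm_relax}. Since $d_H^2\le2$, we
may assume that $I=\{1,\dots,|I|\}$ with $|I|\le t$. The translates of $I$ in
$\Lambda$ split into $|I|$ families of disjoint intervals. So, for a regular
initial configuration, the relative entropies of the marginals of $\mu_t$ on
these translates add up to at most $|I|\,nH(t)$. The law of $\eta_t|_I$ is within
$t^{-10}$, in total variation, of a mixture of such marginals, taken over regular
initial configurations and over translations by $x\in[n/4,3n/4]$. The function
$d_H(\cdot,\nu^I)^2$ is convex and is bounded by the relative entropy. Hence
Theorem~\ref{thm_entropy} gives the upper bound.

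Let $p$ be the law of $\eta_t(0)$, and let $\epsilon_t=t^{-1/3}\log^2t$. We have
just shown that $d_H(p,\nu)^2\le C\epsilon_t$. For $k\ge1$, the Cauchy--Schwarz
inequality gives
\begin{equation}\label{trunc}
\Big|\sum_{j\le k}j\,\big(p(j)-\nu(j)\big)\Big|\le
d_H(p,\nu)\Big(2\sum_{j\le k}j^2\big(p(j)+\nu(j)\big)\Big)^{1/2}
\le C\sqrt{k\epsilon_t}\,.
\end{equation}
With $k=t^{1/3}/\log^3t$, this shows that the mean mass at sites of size at most
$k$ tends to $\rho_c$. By \eqref{third}, the mean mass at sites of size above
$t^{1/3}\log^2t$ is at most $C/\log^2t$. This proves \eqref{excess}.

The upper bound in \eqref{second} follows from \eqref{third}, since
$(\E\,\eta_t(0)^2)^2\le\rho\,\E\,\eta_t(0)^3$. For the lower bound, take
$k=c_0/\epsilon_t$ in \eqref{trunc}, with $c_0>0$ small. Then
\begin{equation}\label{big}
\E\big[\eta_t(0);\ \eta_t(0)>k\big]\ge(\rho-\rho_c)/2,
\end{equation}
and so $\E\,\eta_t(0)^2\ge k(\rho-\rho_c)/2$.

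Finally, \eqref{big}, \eqref{third} and H\"older's inequality give
$p((k,\infty))\ge ct^{-1/3}/\log t$. On the other hand,
$\nu((k,\infty))\le Ck^{-2}$, which is much smaller. The Hellinger distance does
not increase under maps, so for every non-empty $I$
\[
d_H\big(\law(\eta_t|_I),\nu^I\big)\ge
p\big((k,\infty)\big)^{1/2}-\nu\big((k,\infty)\big)^{1/2}.
\]
This is the lower bound of Theorem~\ref{thm_relax}. \qed

\appendix

\section{Two estimates for distributions on the integers}

\subsection{Proof of Lemma~\ref{lem_det}}\label{app1}
The bound on $\chi_L$ follows from \eqref{rates}. Let $p$ have a finite mean, and
write $\phi=p[g]$, $e_k=e_k(p)$ and $\vartheta(k)=\min\{k,L\}$. Since
$\sum_ke_k=0$,
\[
p[g\vartheta]-\phi\big(p[\vartheta]+1-p([L,\infty))\big)
=\sum_{k\ge0}\vartheta(k+1)\,e_k=\sum_{k<L}(k+1-L)\,e_k .
\]
We write $k=\vartheta(k)+(k-L)_+$ in \eqref{w} and use this identity. With
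$\zeta=p[\vartheta]-p([L,\infty))\ge0$, the result is
\begin{equation}\label{ident}
p[w_a]=(\phi-1)(a-\zeta)+p[\chi_L]+\sum_{k<L}(L-k-1)\,e_k .
\end{equation}
For $p=\nu$ we have $\phi=1$, $e_k=0$ and $\sum_kkg(k)\nu(k)=\rho_c+1$. The last
relation gives $\nu[w_a]=0$, and then \eqref{ident} gives $\nu[\chi_L]=0$.

Now let $p$ have mean at most $\sqrt L$. If $\mathcal E_L(p)\ge1$, then
\eqref{d1} and \eqref{d2} hold because their left-hand sides are bounded. So we
assume that $|e_k|\le L^{-\alpha}$ for $k\le L^4$. By \eqref{nu} and the choice
of $\alpha$, the ratio $v=p/\nu$ satisfies
\begin{equation}\label{rec}
v(k+1)=\phi\,v(k)+e_k/\nu(k)=\phi\,v(k)+O(L^{-8}),\qquad k\le L^4 .
\end{equation}

We claim that $\phi\le1+L^{-3}$. Suppose not. We iterate \eqref{rec} downwards
from $L^4$, where $v\le CL^{4b}$. For $k\le L^4/2$ this gives
$v(k)\le CL^{4b}e^{-L/4}+CL^{-4}$. Hence $p([0,L^4/2])\le CL^{-4}$, which
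contradicts the bound on the mean when $L$ is large.

Next we iterate \eqref{rec} upwards. With $\phi_*=\min\{\phi,1\}$ we get
\[
v(k)=\big(1+O(1/L)\big)\,v(0)\,\phi_*^k+O(L^{-6}),\qquad k\le L^2 .
\]
Since $p$ has total mass one, $v(0)\sum_{k\le L^2}\phi_*^k\nu(k)\le1+C/L$. The
probability measure proportional to $\phi_*^k\nu(k)\I_{\{k\le L^2\}}$ has a
non-increasing density with respect to $\nu$, so its mean is at most $\rho_c$.
Therefore
\[
\zeta\le\sum_{k\le L^2}k\,p(k)+L\,p\big((L^2,\infty)\big)\le\rho_c+CL^{-1/2}.
\]
For large $L$ and $a\in[\rho_*,2\rho_+]$ we thus have $c\le a-\zeta\le2\rho_+$.

The last sum in \eqref{ident} is at most $L^{2-\alpha}$ in absolute value, and
its square is at most $\mathcal E_L(p)$. So \eqref{ident} implies \eqref{d2}. It
also implies \eqref{d1}, because $\phi-1\le L^{-3}$ and
$p[\chi_L]\le Cp([L,\infty))\le CL^{-1/2}$. \qed

\subsection{Proof of Lemma~\ref{lem_hardy}}\label{app2}
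If $\varphi<1/2$, then $\Xi\ge1/4$ and both estimates are trivial. Let
$\varphi\ge1/2$. Put $f=\sqrt p$, $\pi(k)=\varphi^k\nu(k)$ and
$d_k=\sqrt{g(k+1)}f(k+1)-\sqrt\varphi f(k)$, so that $Q=\sum_kd_k^2$. Then
\[
\frac{f(k+1)}{\sqrt{\pi(k+1)}}-\frac{f(k)}{\sqrt{\pi(k)}}
=\frac{d_k}{\sqrt{\varphi\,\pi(k)}} .
\]
By summation and the Cauchy--Schwarz inequality, for $j,k\le4K$,
\begin{equation}\label{tele}
\Big(f(k)-f(j)\sqrt{\pi(k)/\pi(j)}\Big)^2\le CKQ\,\max_i\frac{\pi(k)}{\pi(i)},
\end{equation}
where $i$ ranges over the integers between $j$ and $k$.

Let $A\ge2b$ be a constant, let $\lambda=(\log\varphi)_+$, and put
$k_*=\min\{2K,\lceil A/\lambda\rceil\}$. Here $k_*=2K$ if $\lambda=0$. Since
$\lambda\le|\varphi-1|$,
\begin{equation}\label{tail}
\nu\big((k_*,\infty)\big)\le Ck_*^{-2}\le C\,\Xi .
\end{equation}

For $i\le k\le k_*$ we have $\pi(k)/\pi(i)\le C_A$ and
$|\varphi^{k/2}-1|\le C_Ak|\varphi-1|$. We use \eqref{tele} with $j=0$, and put
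$c_*=f(0)/\sqrt{\nu(0)}\le C$. As $\sum_kk^2\nu(k)<\infty$, we obtain
\begin{equation}\label{left}
\sum_{k\le k_*}\big(f(k)-c_*\sqrt{\nu(k)}\big)^2\le C_A\,\Xi .
\end{equation}

Suppose that $k_*<2K$. Then $\lambda>A/(2K)$. For $k_*\le k\le i$ we have
$b/(1+k)\le\lambda/2$, and so
\[
\frac{\pi(k)}{\pi(i)}\le Ce^{-\lambda(i-k)}\Big(\frac{1+i}{1+k}\Big)^b
\le Ce^{-\lambda(i-k)/2},
\]
with $C$ independent of $A$. For $k_*<k\le2K$ and $3K<j\le4K$, \eqref{tele}
therefore gives $p(k)\le Ce^{-A/4}p(j)+CKQ$. We average over $j$ and sum over
$k$:
\begin{equation}\label{right}
p\big((k_*,2K]\big)\le Ce^{-A/4}\,p\big((2K,\infty)\big)+CK^2Q .
\end{equation}
This bound is trivially true also when $k_*=2K$.

By \eqref{left} and $\nu((K,\infty))\le CK^{-2}$, the mass of $p$ in $(K,k_*]$ is
at most $C_A\Xi$. Together with \eqref{right}, this proves \eqref{h1}, if $A$ is
chosen so that $Ce^{-A/4}\le\theta$.

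For \eqref{h2} take $A=2b$. From \eqref{tail}, \eqref{left} and \eqref{right},
\[
\|f-c_*\sqrt\nu\|_{\ell_2}^2\le C\,\Xi+C\,p\big((K,\infty)\big).
\]
Both $f$ and $\sqrt\nu$ are unit vectors, so
$|1-c_*|\le\|f-c_*\sqrt\nu\|_{\ell_2}$. Hence
$d_H(p,\nu)\le2\|f-c_*\sqrt\nu\|_{\ell_2}$. \qed

\end{document}
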